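\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage[unicode]{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ts}{\mathscr{T}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ra}{\rightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

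\allowdisplaybreaks

\begin{document}

\title[Operators without invariant subspaces]{Operators without invariant subspaces on spaces with a basis equivalent to its square, with application to Tsirelson's space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we solve the invariant subspace problem in the negative for a large class of real and complex Banach spaces, including reflexive spaces which contain no subsymmetric basic sequence. We show that a separable Banach space carries a quasinilpotent operator without non-trivial closed invariant subspaces as soon as one of its infinite-dimensional complemented subspaces has an unconditional basis which is permutatively equivalent to its square. In particular, such operators exist on Tsirelson's space, on its dual, and on its $p$-convexifications. The same conclusion holds for every unconditional sum of spaces with $1$-unconditional bases whose dimensions tend to infinity. All these results follow from one criterion, which also covers Read's theorems on $\ell_1$ and $c_0$ and the recent counterexamples on $\ell_2$ and $L_p$. The proof replaces the averaging over symmetric copies, used on Hilbert space, by a telescoping identity which is bilinear in a vector and a functional.
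\end{abstract}

\maketitle

{\hypersetup{linkcolor=black}
\setcounter{tocdepth}{1}
\tableofcontents
}

\section{Introduction}

The invariant subspace problem for a separable infinite-dimensional Banach space $X$ asks whether every bounded operator on $X$ has a closed invariant subspace other than $\{0\}$ and $X$. An operator with no such subspace is called \emph{transitive}. The books \cite{RR,CP} give a general account of the subject. Over the complex field, compact operators are never transitive \cite{AS}, and neither are the operators which commute with a non-zero compact operator \cite{Lom}. The answer to the problem depends on the space. It is positive for the spaces of Argyros and Haydon \cite{AH} and of Argyros and Motakis \cite{AM}, the second of which is reflexive. It is negative for Enflo's space \cite{Enf} and, by the work of Read, for $\ell_1$ \cite{Read85,Read97} and for the separable spaces which contain a complemented copy of $\ell_1$ or a copy of $c_0$ \cite{Read88,Read89}. Grivaux and Roginskaya \cite{GR} extended Read's method to $\ell_p$-sums of copies of a non-reflexive space with a basis. All of these counterexamples live on non-reflexive spaces.

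The first reflexive counterexamples are very recent. After the negative solution of the hyperinvariant subspace problem \cite{OAI}, a transitive operator on $\ell_2$ was constructed in \cite{Cl}. We refer to \cite{Tao} for an exposition and to \cite{Bad,KL} for quasinilpotent, real and sectorial versions. The construction has been carried over to reflexive $L_p$ spaces in \cite{Lp}. Since both answers now occur among reflexive spaces, one would like to know which features of a space produce a transitive operator. The reflexive spaces treated in these papers are highly symmetric, and they contain complemented copies of some $\ell_p$. The standard test case beyond them is Tsirelson's space \cite{Tsi,FJ,CS}, which is reflexive and contains no subsymmetric basic sequence. To our knowledge, the problem has been open for this space.

In this paper, we show that neither symmetry nor non-reflexivity is needed. Our first main result, Theorem \ref{t:main1}, constructs a quasinilpotent transitive operator on every space which contains a certain triply indexed array of vectors. The array must allow a change of its first index and a shift of its second index, with arbitrary constants. Nothing is assumed about the growth of the norms of long sums of its vectors.

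As in \cite{Cl}, our operator is a limit of operators built from cyclic nilpotent matrices. We also take from there the idea of joining two copies of a matrix by a very small coupling, in such a way that polynomials can still act separately on the copies. The choice of finitely many polynomials by compactness, and the use of a biorthogonal system to treat a complementary subspace, are familiar from Read's work. The difficulty is to pass to the limit. The polynomial which works at a given step has a very large norm, while the tail of a given vector may decay arbitrarily slowly. On Hilbert space one spreads the vector over exponentially many symmetric copies and applies Chebyshev's inequality, see \cite[Lemma 2.3]{Bad}. This is not available in Tsirelson's space. We instead add one copy at each step, organize its coordinates in rows, and damp the old rows by a factor $1/2$. If a functional $\zeta$ annihilates the orbit of a vector $\xi$, then a non-zero entry produced by $\xi$ in one row forces a linear relation on the values of $\zeta$ in the next row. These relations telescope, see \eqref{e:telescope}, and leave only products of one coordinate of $\xi$ with one coordinate of $\zeta$. Such products are summable by unconditionality. The resulting bound does not depend on the norms of the polynomials that were used.

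Our second main result, Theorem \ref{t:main2}, finds the required array in three classes of spaces. The first consists of the spaces with an unconditional basis which is permutatively equivalent to its square. It includes Tsirelson's space, its convexifications and their duals. The other two classes consist of unconditional sums of Banach spaces. Our results do not cover every space with an unconditional basis, see Remark \ref{r:limit}.

The rest of the paper is organized as follows. We state the main results in Section \ref{s:main} and discuss examples in Section \ref{s:examples}. Section \ref{s:outline} reduces the proofs to a few propositions. Section \ref{s:prelim} gathers the facts on nilpotent matrices that we need, which are proved in Appendix \ref{s:app}. The proofs of Theorems \ref{t:main1} and \ref{t:main2} are completed in Sections \ref{s:proof1} and \ref{s:proof2} respectively.

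\subsection{Notations}
The following conventions are in force throughout the article.
\begin{itemize}
\item The scalar field $\F$ is $\mathbb R$ or $\mathbb C$, and $\N=\{1,2,\ldots\}$. Operators are bounded and linear. An operator $T$ is quasinilpotent if $\|T^k\|^{1/k}\ra0$.
\item All polynomials which are applied to operators have coefficients in $\F$ and zero constant term, unless we say otherwise.
\item For a finite set $I$, the space $\F^I$ carries the $\ell_1$ norm, and matrices carry the associated operator norm. If $I\subset I'$, then vectors and matrices on $\F^I$ are extended by zero to $\F^{I'}$.
\item Following \cite{Bad}, a \emph{block} is a cyclic nilpotent operator on a non-zero finite-dimensional space, that is, a single nilpotent Jordan cell.
\item A \emph{Markushevich basis} of $X$ is a countable biorthogonal system whose vectors have dense span and whose functionals separate the points of $X$.
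\item We write $\delta_N=8^{-N}$.
\end{itemize}

\section{Main Results}\label{s:main}

We begin with the assumption on the space. Its first part is a normalization. Its second part asks that certain shifts of an array be unconditionally bounded.

\begin{assumption}\label{a:array}
The Banach space $X$ has a Markushevich basis which contains distinct members $(e_{j,m,\nu},e^*_{j,m,\nu})$, indexed by $\nu\in\N$ and $1\leq j,m\leq\nu$, with the following properties.
\begin{enumerate}
\item[1.] $\|e_{j,m,\nu}\|=1$ for all indices, and $\beta:=\sup\|e^*_{j,m,\nu}\|<\infty$.
\item[2.] For all $i,j\in\N$, $\ell\in\Z$ and $\xi\in X$, the series
\begin{align}\label{e:series}
\sum_{m,\nu}e^*_{i,m,\nu}(\xi)\,e_{j,m+\ell,\nu}
\end{align}
converges unconditionally. The sum is over the pairs $(m,\nu)$ for which the term is defined.
\end{enumerate}
\end{assumption}

No uniformity in $i$, $j$ or $\ell$ is required. Our first main result is the following criterion.

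\begin{theorem}\label{t:main1}
Let $X$ be a real or complex Banach space satisfying Assumption \ref{a:array}. Then there is a quasinilpotent operator on $X$ whose only closed invariant subspaces are $\{0\}$ and $X$.
\end{theorem}

Our second main result verifies the assumption. Before stating it, we recall two notions.

\begin{definition}\label{d:square}
A normalized unconditional basis $(u_k)_{k\in\N}$ is \emph{permutatively equivalent to its square} if there are injections $\pi_0,\pi_1:\N\ra\N$, whose ranges partition $\N$, such that both $(u_{\pi_0(k)})$ and $(u_{\pi_1(k)})$ are equivalent to $(u_k)$.
\end{definition}

\begin{definition}
Let $U$ be a Banach space with a normalized $1$-unconditional basis $(u_k)_{k\in\N}$, and let $Z_k$ be Banach spaces. The \emph{unconditional sum} $(\bigoplus_kZ_k)_U$ consists of the sequences $(\xi_k)$ with $\xi_k\in Z_k$ for which $\sum_k\|\xi_k\|u_k$ converges, and its norm is $\|\sum_k\|\xi_k\|u_k\|_U$.
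\end{definition}

\begin{theorem}\label{t:main2}
Let $X$ be a separable real or complex Banach space. Suppose that a complemented subspace of $X$ is isomorphic to a space $Y$ of one of the following kinds.
\begin{enumerate}
\item $Y$ has a normalized unconditional basis $(u_k)_{k\in\N}$ which is permutatively equivalent to its square.
\item $Y=(\bigoplus_kZ_k)_U$, where $\dim Z_k\ra\infty$, each $Z_k$ has a $1$-unconditional basis, and $U$ is arbitrary.
\item $Y=(\bigoplus_kZ_k)_U$, where $\dim Z_k\ra\infty$, the spaces $Z_k$ are arbitrary, and the left and right shifts are bounded on $U$.
\end{enumerate}
Then $X$ satisfies Assumption \ref{a:array}. Consequently, $X$ carries a quasinilpotent transitive operator.
\end{theorem}

In (2) and (3) the spaces $Z_k$ are allowed to be infinite-dimensional.

\begin{corollary}\label{c:tsirelson}
Tsirelson's space $\Ts$, its $p$-convexifications $\Ts^{(p)}$ for $1<p<\infty$, and the duals of these spaces carry quasinilpotent transitive operators, over both scalar fields.
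\end{corollary}

\begin{remark}
Every subsymmetric basis is equivalent to its square. Hence Theorem \ref{t:main2}(1) applies to every separable space with a complemented copy of $c_0$ or of $\ell_p$, $1\leq p<\infty$. This gives the existence of transitive operators on the spaces of \cite{Read85,Read88,Read89,GR,Cl} and on $L_p[0,1]$ by a single argument, in which reflexivity plays no role.
\end{remark}

\begin{remark}\label{r:limit}
Some hypothesis on $X$ is necessary, by \cite{AH,AM}. We do not know whether every infinite-dimensional complex space with an unconditional basis carries a transitive operator. Assumption \ref{a:array} produces a complemented subspace of the form $Y\oplus Y$ with $\dim Y=\infty$. Our method therefore says nothing about spaces with very few operators, such as the space of Gowers \cite{Gow}.
\end{remark}

\section{Examples}\label{s:examples}

In this section we check the hypotheses of Theorem \ref{t:main2} for some concrete spaces. In particular, we deduce Corollary \ref{c:tsirelson}.

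\subsection{Tsirelson Spaces}
We use the description of Figiel and Johnson \cite{FJ}. The space $\Ts$ is the completion of the finitely supported sequences under the norm determined by
\begin{align*}
\|x\|=\max\Big\{\|x\|_\infty,\ \frac12\sup\sum_{s=1}^k\|x\mathbf 1_{A_s}\|\Big\},
\end{align*}
where the supremum is over $k\in\N$ and finite sets $k\leq A_1<\cdots<A_k$. Its dual is the original space of \cite{Tsi}. Both spaces are reflexive and contain no subsymmetric basic sequence \cite{CS}.

The unit vector basis $(t_k)$ of $\Ts$ is $1$-unconditional, and both $(t_{2k-1})$ and $(t_{2k})$ are equivalent to $(t_k)$, see \cite[Chapter I]{CS}. The norm of $\Ts^{(p)}$ is $x\mapsto\||x|^p\|^{1/p}$, so the same equivalences hold there. By unconditionality they pass to the biorthogonal functionals, which form a basis of the dual space by reflexivity. Corollary \ref{c:tsirelson} now follows from Theorem \ref{t:main2}(1). In particular, the weak Hilbert space $\Ts^{(2)}$ \cite{Pis}, which contains no copy of $\ell_2$, carries a transitive operator.

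\subsection{Unconditional Sums}
Theorem \ref{t:main2}(2) applies to $(\bigoplus_k\ell_{p_k}^{k})_U$ for all exponents $p_k\in[1,\infty]$ and all $U$, however few operators $U$ has. Theorem \ref{t:main2}(3) applies to $(Z\oplus Z\oplus\cdots)_U$ for every separable infinite-dimensional $Z$, provided that the shifts are bounded on $U$. Here $Z$ may be one of the spaces of \cite{AH,AM}.

\section{Proof Outlines}\label{s:outline}

\subsection{Proof of Theorem \ref{t:main1}}\label{s:prft1}
By Assumption \ref{a:array} and the uniform boundedness principle, there is a non-decreasing function $\kappa:\N\ra[1,\infty)$ such that
\begin{align}\label{e:kappa}
\sum_{m,\nu}|e^*_{i,m,\nu}(\xi)|\,|\zeta(e_{j,m+\ell,\nu})|\leq\kappa(r)\|\xi\|\|\zeta\|\qquad\text{whenever }i,j,|\ell|\leq r,
\end{align}
for all $\xi\in X$ and $\zeta\in X^*$. Hence every subseries of \eqref{e:series} defines an operator of norm at most $\kappa(r)$. Moreover, for fixed $i$ and $\xi$ we have $e^*_{i,m,\nu}(\xi)\ra0$ as $\nu\ra\infty$, uniformly in $m$.

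We first describe the objects that will be constructed.

\smallskip
\noindent\emph{Coordinate spaces.} For $N\geq1$ we shall choose a finite set $I_N\subset\N\times\{1,\ldots,N\}$. We say that the index $(j,m)$ lies in \emph{row} $m$. Put $a_N=|I_1|+\cdots+|I_N|$, with $a_0=0$, and
\begin{align*}
I_N^+=I_N\cup\big(\{1,\ldots,a_{N-1}\}\times\{N+1\}\big),\qquad I_0^+=\emptyset.
\end{align*}
We require that $I_N^+\subsetneq I_{N+1}$. Define
\begin{align*}
D_N=\F^{I_N},\qquad E_N=\F^{a_N},\qquad G_N=\F^{I_N^+}=E_{N-1}\oplus D_N,
\end{align*}
where $E_{N-1}$ occupies row $N+1$ of $G_N$. Thus $D_N\subset G_N\subset D_{N+1}$, $E_N\subset E_{N+1}$ and $\dim G_N=a_N$. Let $G_N^{\geq m}$ be the span of the coordinates of $G_N$ in the rows $m,m+1,\ldots,N+1$. For $y\in E_{m-2}$ we write $[y]_m\in G_{m-1}$ for the copy of $y$ in row $m$. We use the same notation for matrices on $E_{m-2}$. Finally, put $W_N=a_N^2\kappa(r_N)$, where $r_N$ is the largest of $a_N$ and of the entries of the pairs in $I_N^+$.

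\smallskip
\noindent\emph{Embeddings.} We shall choose integers $\nu_1<\nu_2<\cdots$ and linear maps $J_N:D_N\ra X$. Taken together, the maps $J_N$ send the unit vectors of $D_1,D_2,\ldots$ bijectively onto the Markushevich basis, and
\begin{align}\label{e:position}
J_N\text{ sends the unit vector of index }(j,m)\in I_{N-1}^+\text{ to }e_{j,m,\nu_N}.
\end{align}
In particular, $J_N$ is a contraction on $G_{N-1}$. Let $Q_N:X\ra D_N$ be given by the corresponding functionals, so that $Q_NJ_N=I$ and $Q_NJ_M=0$ for $M\neq N$. The spaces $K_N=J_1D_1+\cdots+J_ND_N$ have dense union.

For a matrix $b$ on $G_N$, a matrix $c$ on $E_N$ and $n\geq N+2$, define
\begin{align*}
\sfB_N(b)=\sum_{M>N}J_MbQ_M,\qquad\sfC_n(c)=\sum_{M\geq n}\sum_{m=n}^MJ_M[c]_mQ_M.
\end{align*}
By \eqref{e:position}, each entry of $b$ or $c$ contributes a multiple of a subseries of \eqref{e:series}. Hence both sums converge strongly, and
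\begin{align}\label{e:BC}
\|\sfB_N(b)\|\leq W_N\|b\|,\qquad\|\sfC_n(c)\|\leq W_N\|c\|,\qquad\sfC_n(c)\ra0\text{ strongly as }n\ra\infty.
\end{align}

\smallskip
\noindent\emph{Changes of coordinates.} We shall choose isomorphisms $\Lambda_N:D_N\ra\F^{|I_N|}$, and we put $\Theta_N=I\oplus\Lambda_N:G_N\ra E_N$. Starting from $R_0=0$ and $\Psi_0=0$, define operators on $X$ by
\begin{align}\label{e:recursion}
F_N=\tfrac12(Q_N-R_{N-1}),\qquad R_N=(\Psi_{N-1},F_N),\qquad\Psi_N=\Theta_NR_N=(\Psi_{N-1},\Lambda_NF_N).
\end{align}
They take values in $D_N$, $G_N$ and $E_N$ respectively, and they depend only on $Q_1,\ldots,Q_N$. The coordinates of $\Psi_N$ are the first $a_N$ terms of a fixed sequence of functionals $\psi_1,\psi_2,\ldots$. The recursion is triangular, so $R_N$ and $\Psi_N$ are bijective when restricted to $K_N$. We denote the inverses by $R_N^{-1}:G_N\ra K_N$ and $L_N:E_N\ra K_N$.

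\begin{lemma}\label{l:lift}
For $g\in G_N$, $f\in D_N$ and $y\in E_{N-1}$ we have
\begin{align}
L_{N+1}\Theta_Ng&=R_N^{-1}g+J_{N+1}g,\label{e:lift1}\\
L_{N+1}\Theta_N(0,f)&=(2J_N+J_{N+1})f,\label{e:lift2}\\
L_{N+1}y&=L_Ny+J_{N+1}[y]_{N+1}.\label{e:lift3}
\end{align}
\end{lemma}
\begin{proof}
The vector $v=R_N^{-1}g+J_{N+1}g\in K_{N+1}$ satisfies $R_Nv=Q_{N+1}v=g$. Hence $F_{N+1}v=0$ and $\Psi_{N+1}v=\Theta_Ng$, which is \eqref{e:lift1}. The other two identities follow from $R_N^{-1}(0,f)=2J_Nf$ and $R_N^{-1}(y,0)=L_Ny$.
\end{proof}

The following proposition contains the construction. We postpone its proof to Section \ref{s:construction}.

\begin{prop}\label{p:construction}
The objects above can be chosen, together with a quasinilpotent operator $T$ on $X$, blocks $b_N$ on $G_N$, polynomials $h_{N+1}$ and finite sets of polynomials $\cQ_N\subset\cP_N$, so that the following holds for all $N\geq1$. Here $c_N=\Theta_Nb_N\Theta_N^{-1}$.
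\begin{enumerate}[label=\textup{(P\arabic*)}]
\item $\|\Lambda_N\|\leq1$ and $W_N\|\Lambda_NF_N\|\leq\delta_N$.
\item Let $m\leq N+1$, let $f\in G_N$ satisfy $\|f\|\leq\beta a_N+\|R_N\|$ and $\dist(f,G_N^{\geq m})\geq\delta_N$, and let $u\in G_N^{\geq m}$ satisfy $\|u\|\leq1$. Then there is $q\in\cQ_N$ with
\begin{align*}
\|q(b_N)f-u\|\leq\frac{\delta_N}{W_N(1+\|R_N^{-1}\|)}.
\end{align*}
\item For every $p\in\cP_N$,
\begin{align*}
\big\|(p\circ h_{N+1})(T)-L_{N+1}p(c_N)\Psi_N-\sfC_{N+2}(p(c_N))\big\|\leq\delta_N.
\end{align*}
\item For every $p\in\cP_N$, the polynomial $p'=p\circ h_{N+1}$ belongs to $\cP_{N+1}$, and the matrix $\Delta=p'(c_{N+1})-p(c_N)$ on $E_{N+1}$ satisfies
\begin{align*}
W_{N+1}\|\Delta\|\leq\delta_N,\qquad\|L_{N+2}\Delta\Psi_{N+1}\|\leq\delta_N.
\end{align*}
\item For every $q\in\cQ_N$ there is $p\in\cP_{N+1}$ with $W_{N+1}\|p(c_{N+1})\|\leq\delta_N$ and
\begin{align*}
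\big\|L_{N+2}p(c_{N+1})\Psi_{N+1}-(2J_{N+1}+J_{N+2})q(b_N)F_{N+1}\big\|\leq\delta_N.
\end{align*}
\end{enumerate}
\end{prop}

Notice that (P1) gives $\|\Theta_N\|\leq1$ and $\|\Psi_N\|\leq1/7$ for all $N$. Now suppose that $T$ has a non-trivial closed invariant subspace. By the Hahn--Banach theorem there are $\xi\in X$ and $\zeta\in X^*$ with
\begin{align}\label{e:pair}
\|\xi\|=\|\zeta\|=1,\qquad\zeta(T^k\xi)=0\quad\text{for all }k\geq1.
\end{align}
We use \eqref{e:pair} only through the following consequence of (P3),
\begin{align}\label{e:basic}
\big|\zeta(L_{N+1}p(c_N)\Psi_N\xi)\big|\leq\big\|\sfC_{N+2}(p(c_N))\xi\big\|+\delta_N,\qquad p\in\cP_N.
\end{align}
By \eqref{e:lift3}, the vector $L_Ny$ gains a new copy of $y$ at every step, so it does not converge as $N\ra\infty$ unless $y=0$. The key point is that the values of $\zeta$ on these copies are nevertheless summable. For $n\geq3$ put
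\begin{align*}
\sigma_n(j)=\sum_{m\geq n,\ a_{m-2}\geq j}|\zeta(e_{j,m,\nu_m})|.
\end{align*}
The functionals of the Markushevich basis separate points, and $\Psi_N$ is injective on $K_N$. We can therefore fix $i$ with $\alpha:=\psi_i(\xi)\neq0$. The next proposition is proved in Section \ref{s:summable}.

\begin{prop}\label{p:summable}
Assume \eqref{e:pair}. There are $A>0$ and $n_0\in\N$ such that for all $n\geq n_0$ and $j\in\N$,
\begin{align}\label{e:sigma}
\sigma_n(j)\leq A\Big(\delta_n+\sum_{\nu\geq n}\sum_m|e^*_{i,m,\nu}(\xi)|\,|\zeta(e_{j,m+1,\nu})|\Big).
\end{align}
In particular, $\sigma_n(j)\ra0$ as $n\ra\infty$ for each $j$, and $\sigma_n(j)\leq2AW_k$ whenever $n\geq n_0$ and $i,j\leq a_k$.
\end{prop}

With this estimate we can follow a polynomial chosen at step $n$ through all later steps. This gives the following result, which is proved in Section \ref{s:vanish}.

\begin{prop}\label{p:vanish}
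Assume \eqref{e:pair}. For all large $n$ and all $y\in E_{n-1}$ with $\|y\|\leq1$,
\begin{align*}
\limsup_{N\ra\infty}|\zeta(L_Ny)|\leq2(1+2A)\delta_{n-1}.
\end{align*}
\end{prop}

In Section \ref{s:complete} we combine the last two propositions to obtain $\|\zeta\|\leq2/7$, which contradicts \eqref{e:pair}.

\subsection{Proof of Theorem \ref{t:main2}}\label{s:prft2}
We use the theorem of Ovsepian and Pe{\l}czy\'nski \cite{OP}, \cite[Theorem 1.f.4]{LT}: every separable Banach space has a Markushevich basis of unit vectors whose functionals have norm at most $20$. In finite dimensions one can take an Auerbach basis.

Assumption \ref{a:array} is preserved by isomorphisms. Indeed, renormalizing the vectors multiplies the terms of \eqref{e:series} by bounded scalars, which does not affect unconditional convergence. Now let $\Pi$ be a projection of $X$ onto $Y$. A Markushevich basis of $Y$ and one of $\ker\Pi$ together form a Markushevich basis of $X$, once their functionals are composed with $\Pi$ and $I-\Pi$ respectively. The series \eqref{e:series} for $\xi\in X$ is then the series for $\Pi\xi\in Y$. Thus Theorem \ref{t:main2} follows from Theorem \ref{t:main1} and the next proposition, which we prove in Section \ref{s:proof2}.

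\begin{prop}\label{p:arrays}
Each space $Y$ in Theorem \ref{t:main2} satisfies Assumption \ref{a:array}.
\end{prop}

\section{Preliminary Results on Nilpotent Matrices}\label{s:prelim}

This section contains three finite-dimensional lemmas, whose proofs are given in Appendix \ref{s:app}. The first one allows us to shrink a block and to join two blocks.

\begin{lemma}\label{l:join}
Let $c$ and $d$ be blocks on $E$ and $D$ respectively.
\begin{enumerate}
\item[(a)] There are isomorphisms $\Lambda:D\ra\F^{\dim D}$ for which both $\|\Lambda\|$ and $\|\Lambda d\Lambda^{-1}\|$ are arbitrarily small.
\item[(b)] There is $V:D\ra E$ such that $\left(\begin{smallmatrix}c&\gamma V\\0&d\end{smallmatrix}\right)$ is a block on $E\oplus D$ for every $\gamma\neq0$.
\end{enumerate}
\end{lemma}

The second lemma says that a vector which stays away from an invariant subspace of a block generates this subspace in a uniform way.

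\begin{lemma}\label{l:generate}
Let $b$ be a block on $G$, let $H$ be an invariant subspace of $b$, and let $\rho,\theta,\eta>0$. There is a finite set $\cQ$ of polynomials with the following property. If $\|f\|\leq\rho$, $\dist(f,H)\geq\theta$, $u\in H$ and $\|u\|\leq1$, then $\|q(b)f-u\|\leq\eta$ for some $q\in\cQ$.
\end{lemma}

The last lemma produces a nilpotent perturbation of a matrix which a polynomial can tell apart from the original. It plays the role of the separation step of \cite{Cl}, compare \cite[Proposition 3.2]{Bad}. We need two additional features: a given chain of invariant subspaces is respected, and the number of new coordinates does not depend on the accuracy.

\begin{lemma}\label{l:separate}
Let $b$ be nilpotent on a space $G$ of dimension $a\geq1$, and let $G=H_1\supset\cdots\supset H_r$ be invariant subspaces of $b$. There are integers $k_1,\ldots,k_r\geq0$, not all zero, with the following property. For every $\omega>0$ there are a block $d$ on $G\oplus\F^{k_1}\oplus\cdots\oplus\F^{k_r}$ and a polynomial $h$ such that
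\begin{enumerate}
\item[(a)] $H_m\oplus\F^{k_m}\oplus\cdots\oplus\F^{k_r}$ is invariant under $d$ for $1\leq m\leq r$,
\item[(b)] $h(z)\equiv z\pmod{z^a}$,
\item[(c)] $\|d-b\oplus0\|<\omega$ and $\|h(d)\|<\omega$.
\end{enumerate}
\end{lemma}

\section{Proof of results from Section \ref{s:prft1}}\label{s:proof1}

We first finish the proof of Theorem \ref{t:main1}, and then prove Propositions \ref{p:construction}, \ref{p:summable} and \ref{p:vanish}.

\subsection{Completing the proof of Theorem \ref{t:main1}}\label{s:complete}
Assume \eqref{e:pair}, and fix $k\in\N$ and $x\in K_k$ with $\|x\|\leq1$. For $n>k$ we have $Q_nx=0$, so \eqref{e:recursion} gives $R_nx=(\Psi_{n-1}x,-\frac12R_{n-1}x)$. Hence $\|R_nx\|\leq\frac17+\frac12\|R_{n-1}x\|$, and
\begin{align}\label{e:twosevenths}
\limsup_{n\ra\infty}\|R_nx\|\leq\tfrac27.
\end{align}
Let $n>k$ be large and put $y=\Psi_{n-1}x=\Theta_{n-1}R_{n-1}x$. By \eqref{e:lift1} and \eqref{e:lift3}, for $N\geq n$,
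\begin{align*}
L_Ny=x+J_nR_{n-1}x+\sum_{m=n+1}^NJ_m[y]_m.
\end{align*}
Apply $\zeta$ and let $N\ra\infty$. Using \eqref{e:position} and Proposition \ref{p:vanish}, we get
\begin{align}\label{e:final}
|\zeta(x)|\leq\|R_{n-1}x\|+\sum_{j\geq1}|\psi_j(x)|\,\sigma_{n+1}(j)+2(1+2A)\delta_{n-1}.
\end{align}
By (P1) we have $W_N\sum_{a_{N-1}<j\leq a_N}|\psi_j(x)|\leq\delta_N$ for every $N$. Proposition \ref{p:summable} and dominated convergence therefore show that the sum in \eqref{e:final} tends to $0$ as $n\ra\infty$. Together with \eqref{e:twosevenths} this gives $|\zeta(x)|\leq2/7$. The union of the spaces $K_k$ is dense, so $\|\zeta\|\leq2/7$. This contradicts \eqref{e:pair} and proves Theorem \ref{t:main1}.

\subsection{Proof of Proposition \ref{p:construction}}\label{s:construction}
We construct the objects by induction, keeping all the subspaces $G_N^{\geq m}$ invariant under $b_N$. The operator $T$ will be the limit of
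\begin{align}\label{e:TN}
T_N=R_N^{-1}b_NR_N+\sfB_N(b_N)+\sfC_{N+2}(c_N).
\end{align}
The operator $T_N$ involves embeddings which are chosen after step $N$. This causes no circularity, because the bounds \eqref{e:BC} do not depend on them.

\subsubsection{Two identities}
The three terms in \eqref{e:TN} act on disjoint sets of coordinates, and each is multiplicative in its matrix. Hence, for every polynomial $p$,
\begin{align}\label{e:pTN}
p(T_N)=R_N^{-1}p(b_N)R_N+\sfB_N(p(b_N))+\sfC_{N+2}(p(c_N)).
\end{align}
Next, regard $c_N\oplus b_N$ as a matrix on $G_{N+1}=E_N\oplus D_{N+1}$. We claim that
\begin{align}\label{e:TNnext}
T_N=R_{N+1}^{-1}(c_N\oplus b_N)R_{N+1}+\sfB_{N+1}(c_N\oplus b_N)+\sfC_{N+3}(c_N).
\end{align}
Indeed, the definitions give $\sfB_N(b_N)=J_{N+1}b_NQ_{N+1}+\sfB_{N+1}(0\oplus b_N)$ and
\begin{align}\label{e:Csplit}
\sfC_{N+2}(c)=\sfB_{N+1}(c\oplus0)+\sfC_{N+3}(c)\qquad\text{for every matrix $c$ on }E_N.
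\end{align}
Moreover, the operator $S=R_N^{-1}b_NR_N+J_{N+1}b_NQ_{N+1}$ has range in $K_{N+1}$ and satisfies
\begin{align*}
\Psi_NS=c_N\Psi_N,\qquad F_{N+1}S=\tfrac12(b_NQ_{N+1}-b_NR_N)=b_NF_{N+1}.
\end{align*}
Thus $S=R_{N+1}^{-1}(c_N\oplus b_N)R_{N+1}$, and \eqref{e:TNnext} follows.

\subsubsection{The induction}
Enumerate the Markushevich basis. Let $I_1=\{(1,1)\}$ and $\nu_1=1$, and let $J_1$ send the unit vector to the first member of the basis. Put $b_1=0$, and let $\Lambda_1$ be a non-zero scalar which satisfies (P1). Then $T_1=0$.

Whenever $b_N$ has been chosen, we finish step $N$ as follows. Lemma \ref{l:generate}, applied to each $G_N^{\geq m}$, gives a finite set $\cQ_N$ which satisfies (P2). With $\cP_0=\cQ_0=\emptyset$, put
\begin{align*}
\cP_N=\cQ_N\cup\{(Nz)^{a_N}\}\cup\{p\circ h_N:p\in\cP_{N-1}\}\cup\{q\circ(z-h_N):q\in\cQ_{N-1}\}.
\end{align*}
With $\vep_0=1$, choose $0<\vep_N\leq\vep_{N-1}/2$ such that for all contractions $S,S'$ on $X$,
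\begin{align}\label{e:tolerance}
\|S-S'\|\leq2\vep_N\quad\text{implies}\quad\|p(S)-p(S')\|\leq\delta_N\quad\text{for all }p\in\cP_N.
\end{align}

We now describe step $N+1$. Apply Lemma \ref{l:separate} to $b_N$ and the chain $G_N^{\geq m}$, $1\leq m\leq N+1$. Form $I_{N+1}$ by adding $k_m$ new indices to row $m$ of $I_N^+$, for each $m$. Choose $\nu_{N+1}>\max\{\nu_N,r_N\}$ so large that no vector of the array with this third index has been used. Define $J_{N+1}$ on $G_N$ by \eqref{e:position}. Then send the new unit vectors to the first members of the Markushevich basis which are still unused. There is at least one new index at every step, so every member is eventually used.

At this point $W_{N+1}$, $F_{N+1}$ and $R_{N+1}$ are determined. Put
\begin{align}\label{e:omega}
\omega=\frac{\min\{\vep_N,\delta_N/2\}}{(1+\|R_{N+1}^{-1}\|)\|R_{N+1}\|+2W_{N+1}}.
\end{align}
We shall choose $h=h_{N+1}$, $\Lambda_{N+1}$ and $b_{N+1}$ so that, with $\tilde h=z-h$, for all $p\in\cP_N$ and $q\in\cQ_N$,
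\begin{align}
\|b_{N+1}-c_N\oplus b_N\|&<\omega,&\|c_{N+1}-c_N\|&<\omega,\label{e:req1}\\
\|(p\circ h)(b_{N+1})-p(c_N)\oplus0\|&<\omega,&\|(p\circ h)(c_{N+1})-p(c_N)\|&<\omega,\label{e:req2}\\
\|(q\circ\tilde h)(b_{N+1})-0\oplus q(b_N)\|&<\omega,&\|(q\circ\tilde h)(c_{N+1})\|&<\omega.\label{e:req3}
\end{align}
The choices are made in the following order.

First, take a block $d$ on $D_{N+1}$ and a polynomial $h$ from Lemma \ref{l:separate}. Since $c_N^{a_N}=0$, we have $h(c_N)=c_N$ and $\tilde h(c_N)=0$. Therefore
\begin{align*}
(p\circ h)(c_N\oplus d)=p(c_N)\oplus p(h(d)),\qquad(q\circ\tilde h)(c_N\oplus d)=0\oplus q(d-h(d)).
\end{align*}
The sets $\cP_N$ and $\cQ_N$ are finite and already fixed. If $\|d-b_N\|$ and $\|h(d)\|$ are small enough, the three inequalities on the left hold with $c_N\oplus d$ in place of $b_{N+1}$.

Second, with $d$ and $h$ fixed, take $\Lambda=\Lambda_{N+1}$ from Lemma \ref{l:join}(a). Our polynomials vanish at $0$. If $\|\Lambda\|$ and $\|\Lambda d\Lambda^{-1}\|$ are small enough, then (P1) holds at step $N+1$, and the three inequalities on the right hold with $c_N\oplus\Lambda d\Lambda^{-1}$ in place of $c_{N+1}$.

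Third, with $\Lambda$ fixed, take $V$ from Lemma \ref{l:join}(b) and put
\begin{align*}
b_{N+1}=\begin{pmatrix}c_N&\gamma V\\0&d\end{pmatrix},\qquad\text{so that}\qquad c_{N+1}=\begin{pmatrix}c_N&\gamma V\Lambda^{-1}\\0&\Lambda d\Lambda^{-1}\end{pmatrix}.
\end{align*}
For small $\gamma\neq0$, all six inequalities hold by continuity. The matrix $b_{N+1}$ is a block, and by Lemma \ref{l:separate}(a) it leaves every $G_{N+1}^{\geq m}$ invariant. This completes the induction.

\subsubsection{Verification of the properties}
Subtract \eqref{e:TNnext} from \eqref{e:TN} at step $N+1$. By \eqref{e:BC}, \eqref{e:omega} and \eqref{e:req1}, we get $\|T_{N+1}-T_N\|\leq\vep_N$. Hence the $T_N$ are contractions, and they converge in norm to a contraction $T$ with $\|T-T_N\|\leq2\vep_N$. By \eqref{e:tolerance},
\begin{align}\label{e:transfer}
\|p(T)-p(T_N)\|\leq\delta_N,\qquad p\in\cP_N.
\end{align}
Since $T_N^{a_N}=0$ by \eqref{e:pTN}, we get $\|T^{a_N}\|\leq N^{-a_N}$. Thus $T$ is quasinilpotent.

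Properties (P1) and (P2) hold by construction. For (P3), let $p\in\cP_N$ and $p'=p\circ h_{N+1}$. By \eqref{e:pTN}, \eqref{e:omega} and \eqref{e:req2}, the operator $p'(T_{N+1})$ is within $\delta_N/2$ of
\begin{align*}
R_{N+1}^{-1}(p(c_N)\oplus0)R_{N+1}+\sfB_{N+1}(p(c_N)\oplus0)+\sfC_{N+3}(p(c_N)).
\end{align*}
By \eqref{e:Csplit}, this equals $L_{N+1}p(c_N)\Psi_N+\sfC_{N+2}(p(c_N))$. Now (P3) follows from \eqref{e:transfer} at step $N+1$.

For (P4) and (P5), note that by \eqref{e:lift1} and \eqref{e:omega}, every matrix $\Gamma$ on $G_{N+1}$ with $\|\Gamma\|<\omega$ satisfies
\begin{align}\label{e:small}
\|L_{N+2}\Theta_{N+1}\Gamma R_{N+1}\|\leq(\|R_{N+1}^{-1}\|+1)\,\omega\,\|R_{N+1}\|\leq\delta_N.
\end{align}
The first bound in (P4) follows from the right inequality in \eqref{e:req2}. The second follows from the left one, from \eqref{e:small}, and from the identity
\begin{align*}
\Delta\Psi_{N+1}=\Theta_{N+1}\big(p'(b_{N+1})-p(c_N)\oplus0\big)R_{N+1}.
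\end{align*}
For (P5), take $p=q\circ(z-h_{N+1})$. The first bound follows from the right inequality in \eqref{e:req3}. Further, $p(c_{N+1})\Psi_{N+1}=\Theta_{N+1}p(b_{N+1})R_{N+1}$, and \eqref{e:lift2} gives
\begin{align*}
L_{N+2}\Theta_{N+1}(0\oplus q(b_N))R_{N+1}=(2J_{N+1}+J_{N+2})q(b_N)F_{N+1}.
\end{align*}
The second bound now follows from the left inequality in \eqref{e:req3} and from \eqref{e:small}.

\subsection{Proof of Proposition \ref{p:summable}}\label{s:summable}
Choose $n_0\geq4$ such that $a_{n_0-3}\geq i$ and
\begin{align}\label{e:n0}
|e^*_{i,m,\nu}(\xi)|\leq|\alpha|/6\qquad\text{for all $\nu\geq n_0-1$ and all $m$ for which this is defined.}
\end{align}
Fix $m\geq n_0$ and $j\leq a_{m-2}$. We follow the index $(i,m-1)$ on the side of $\xi$ and the index $(j,m)$ on the side of $\zeta$. Put
\begin{align*}
x_M=e^*_{i,m-1,\nu_M}(\xi),\qquad\varphi_M=(F_M\xi)(i,m-1)\qquad(M\geq m-1),
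\end{align*}
and $g_M=\zeta(e_{j,m,\nu_M})$ for $M\geq m$. By \eqref{e:position} and \eqref{e:recursion},
\begin{align}\label{e:phi}
\varphi_{m-1}=\tfrac12(x_{m-1}-\alpha),\qquad\varphi_{M+1}=\tfrac12(x_{M+1}-\varphi_M).
\end{align}
We have $|x_M|\leq\beta$, $|\alpha|\leq1\leq\beta$ and $x_M\ra0$. Hence $|\varphi_M|\leq\beta$ and $\varphi_M\ra0$. Moreover, \eqref{e:n0} gives
\begin{align}\label{e:phim}
|\varphi_m|=\big|\tfrac14\alpha-\tfrac14x_{m-1}+\tfrac12x_m\big|\geq|\alpha|/8.
\end{align}

We claim that
\begin{align}\label{e:product}
|\varphi_M(2g_M+g_{M+1})|\leq6\beta\delta_{M-1}\qquad\text{for all }M\geq m.
\end{align}
Write $N=M-1$. If $|\varphi_M|<\delta_N$, the claim follows from $|g_M|,|g_{M+1}|\leq1$. Otherwise, let $f\in G_N$ be the restriction of $F_M\xi$ to $I_N^+$. Then $\|f\|\leq\beta a_N+\|R_N\|$. Since $\varphi_M$ is an entry of $f$ in row $m-1$, we also have $\dist(f,G_N^{\geq m})\geq\delta_N$. Let $u\in G_N^{\geq m}$ be the unit vector of index $(j,m)$. By (P2) there is $q\in\cQ_N$ with $\|q(b_N)f-u\|\leq\delta_N$. Note that $q(b_N)F_M\xi=q(b_N)f$, and that $J_M$ and $J_{M+1}$ are contractions on $G_N$. Hence the polynomial $p\in\cP_M$ from (P5) satisfies
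\begin{align*}
\big\|L_{M+1}p(c_M)\Psi_M\xi-2e_{j,m,\nu_M}-e_{j,m,\nu_{M+1}}\big\|\leq4\delta_N,
\end{align*}
and $\|\sfC_{M+2}(p(c_M))\|\leq W_M\|p(c_M)\|\leq\delta_N$. By \eqref{e:basic} at step $M$, we get $|2g_M+g_{M+1}|\leq6\delta_N$. This proves \eqref{e:product}.

Now \eqref{e:phi} gives the identity
\begin{align}\label{e:telescope}
\varphi_{M+1}g_{M+1}-\varphi_Mg_M=\tfrac12x_{M+1}g_{M+1}-\tfrac12\varphi_M(2g_M+g_{M+1}).
\end{align}
Sum it over $M\geq m$. Using $\varphi_Mg_M\ra0$, \eqref{e:phim} and \eqref{e:product}, we obtain
\begin{align*}
\frac{|\alpha|}8|\zeta(e_{j,m,\nu_m})|\leq|\varphi_mg_m|\leq\frac12\sum_{M>m}|e^*_{i,m-1,\nu_M}(\xi)|\,|\zeta(e_{j,m,\nu_M})|+4\beta\delta_{m-1}.
\end{align*}
Finally, sum over all $m\geq n$ with $a_{m-2}\geq j$. Each pair $(m,\nu_M)$ occurs at most once, and $\nu_M\geq M>n$. This gives \eqref{e:sigma} with $A=300\beta/|\alpha|$. The remaining assertions follow from \eqref{e:kappa}, since $1\leq\kappa(a_k)\leq W_k$.

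\subsection{Proof of Proposition \ref{p:vanish}}\label{s:vanish}
Let $n\geq n_0$ be so large that $\delta_n\leq|\alpha|/4$. The entry of $R_n\xi$ of index $(i,n)$ is $\frac12(e^*_{i,n,\nu_n}(\xi)-\alpha)$. By \eqref{e:n0}, its modulus is at least $\delta_n$. Thus (P2) applies to $f=R_n\xi$ and to $u=(y,0)\in G_n^{\geq n+1}$. We obtain $q\in\cQ_n$ such that
\begin{align*}
q(c_n)\Psi_n\xi=\Theta_nq(b_n)R_n\xi=y+w_n,\qquad\text{where }w_n=\Theta_n\big(q(b_n)f-u\big).
\end{align*}
Put $p_n=q$. For $k>n$ define
\begin{align*}
p_k=p_{k-1}\circ h_k\in\cP_k,\qquad\Delta_k=p_k(c_k)-p_{k-1}(c_{k-1}),\qquad w_k=\Delta_k\Psi_k\xi.
\end{align*}
Then for $N\geq n$,
\begin{align}\label{e:sums}
p_N(c_N)=q(c_n)+\sum_{k=n+1}^N\Delta_k,\qquad p_N(c_N)\Psi_N\xi=y+\sum_{k=n}^Nw_k.
\end{align}
The vectors $w_k\in E_k$ satisfy
\begin{align*}
W_k\|w_k\|\leq\delta_{k-1},\qquad\|L_{k+1}w_k\|\leq\delta_{k-1}.
\end{align*}
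For $k=n$ this follows from (P2) and \eqref{e:lift1}, and for $k>n$ from (P4). By \eqref{e:lift3} and Proposition \ref{p:summable}, for all $N\geq k$,
\begin{align}\label{e:errors}
|\zeta(L_{N+1}w_k)|\leq\|L_{k+1}w_k\|+\|w_k\|\max_{j\leq a_k}\sigma_{k+2}(j)\leq(1+2A)\delta_{k-1}.
\end{align}

Next, consider $\sfC_{N+2}(p_N(c_N))\xi$ and expand it by the first identity in \eqref{e:sums}. By \eqref{e:BC}, each term tends to $0$ as $N\ra\infty$. By \eqref{e:BC} and (P4), the term of $\Delta_k$ has norm at most $\delta_{k-1}$ for all $N\geq k$. Dominated convergence gives $\sfC_{N+2}(p_N(c_N))\xi\ra0$. Hence \eqref{e:basic} shows that
\begin{align*}
\zeta\big(L_{N+1}p_N(c_N)\Psi_N\xi\big)\ra0.
\end{align*}
Combining this with the second identity in \eqref{e:sums} and with \eqref{e:errors}, we conclude that
\begin{align*}
\limsup_{N\ra\infty}|\zeta(L_{N+1}y)|\leq(1+2A)\sum_{k\geq n}\delta_{k-1}\leq2(1+2A)\delta_{n-1}.
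\end{align*}

\section{Proof of results from Section \ref{s:prft2}}\label{s:proof2}

In this section we prove Proposition \ref{p:arrays}, treating the three cases of Theorem \ref{t:main2} in turn.

\subsection{Bases equivalent to their squares}
Let $\pi_0,\pi_1$ be as in Definition \ref{d:square}. Take $(u_k)$ as the Markushevich basis, and put
\begin{align*}
e_{j,m,\nu}=u_k,\qquad\text{where }k=\pi_0^j\pi_1\pi_0^m\pi_1(\nu).
\end{align*}
The maps $\pi_0,\pi_1$ are injective and have disjoint ranges, so distinct triples give distinct vectors. For $s=0,1$, the operator $S_su_k=u_{\pi_s(k)}$ is bounded. By unconditionality, so is its left inverse $S_s'$ which vanishes on the remaining basis vectors. Put $S^{(\ell)}=S_0^\ell$ for $\ell\geq0$ and $S^{(\ell)}=(S_0')^{-\ell}$ for $\ell<0$. The bounded operator
\begin{align*}
S_0^j\,S_1\,S^{(\ell)}\,S_1'\,(S_0')^i
\end{align*}
sends $e_{i,m,\nu}$ to $e_{j,m+\ell,\nu}$ whenever both vectors are defined. Hence \eqref{e:series} is the image under this operator of a subseries of the basis expansion of $\xi$, and it converges unconditionally.

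\subsection{Sums of spaces with unconditional bases}
We use the finite form of the Ramsey argument of Brunel and Sucheston \cite{BS}.

\begin{lemma}\label{l:ramsey}
For every $r$, each sufficiently long normalized $1$-unconditional sequence has a subsequence $v_1,\ldots,v_r$ such that
\begin{align*}
\Big\|\sum_{s=1}^k\lambda_sv_{i_s}\Big\|\leq2\Big\|\sum_{s=1}^k\lambda_sv_{j_s}\Big\|
\end{align*}
for all $k\leq r$, all scalars $\lambda_s$, and all $i_1<\cdots<i_k$ and $j_1<\cdots<j_k$.
\end{lemma}
\begin{proof}
The norms on $\F^k$ which lie between the $\ell_\infty$ and $\ell_1$ norms form a compact set of functions on the unit sphere. They can therefore be divided into finitely many classes, within each of which the ratio of any two norms is at most $2$. Colour each increasing $k$-tuple of vectors by the class of the norm that it induces, and apply Ramsey's theorem successively for $k=1,\ldots,r$.
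\end{proof}

The union of the normalized bases of the spaces $Z_k$ is a Markushevich basis of $Y$ whose functionals have norm $1$. Choose $k_1<k_2<\cdots$ such that the basis of $Z_{k_\nu}$ has a subsequence $v_1,\ldots,v_{\nu^2}$ as in Lemma \ref{l:ramsey}, and put $e_{j,m,\nu}=v_{(j-1)\nu+m}$. For any finite subsum of \eqref{e:series}, the component in $Z_{k_\nu}$ has norm at most $2\|\xi_{k_\nu}\|$. Hence a finite subsum in which all $\nu\geq n$ has norm at most $2\|\sum_{k\geq k_n}\|\xi_k\|u_k\|_U$. This tends to $0$ as $n\ra\infty$, which proves unconditional convergence.

\subsection{Sums over a basis with bounded shifts}
In each $Z_k$ choose a Markushevich basis of unit vectors whose functionals have norm at most $20$. Their union is a Markushevich basis of $Y$. Choose integers $k_\nu$ such that $k_{\nu+1}\geq k_\nu+\nu$ and $\dim Z_k\geq\nu$ for all $k>k_\nu$. Let $e_{j,m,\nu}$ be the $j$-th vector of the basis of $Z_{k_\nu+m}$. For any finite subsum of \eqref{e:series}, the component in $Z_{k+\ell}$ has norm at most $20\|\xi_k\|$. If $C_\ell$ is the norm of the shift by $\ell$ on $U$, then a finite subsum in which all $\nu\geq n$ has norm at most $20C_\ell\|\sum_{k>k_n}\|\xi_k\|u_k\|_U$. This tends to $0$ as $n\ra\infty$, and the proof of Proposition \ref{p:arrays} is complete.

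\appendix

\section{Proof of results from Section \ref{s:prelim}}\label{s:app}

\subsection{Proof of Lemma \ref{l:join}}
Choose a basis $f_1,\ldots,f_r$ of $D$ with $df_k=f_{k+1}$ for $k<r$ and $df_r=0$. For (a), let $\Lambda$ send $f_k$ to $t^k$ times the $k$-th unit vector. Then $\|\Lambda d\Lambda^{-1}\|\leq t$, and $\|\Lambda\|\ra0$ as $t\ra0^+$. For (b), let $V$ send $f_r$ to a cyclic vector of $c$ and the other $f_k$ to $0$. The resulting matrix is nilpotent, and $f_1$ is a cyclic vector for it.

\subsection{Proof of Lemma \ref{l:generate}}
The invariant subspaces of a block form a chain, with exactly one subspace of each dimension. If $f\notin H$, the invariant subspace generated by $f$ therefore contains $H$ strictly. Its image under $b$ has codimension one in it, and so still contains $H$. Hence for every $u\in H$ there is a polynomial $q$, with zero constant term, such that $q(b)f=u$. The same $q$ has error less than $\eta$ on a neighbourhood of $(f,u)$. The admissible pairs $(f,u)$ form a compact set, so finitely many polynomials suffice.

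\subsection{Proof of Lemma \ref{l:separate}}
We move the eigenvalue of $b$ away from $0$, and then restore nilpotency by very small couplings to new coordinates. The second operation is in the spirit of the approximation of normal operators by nilpotent ones \cite{Her}. Below, $0<\rho<1/2$ is a parameter which tends to $0$, and implied constants do not depend on $\rho$. Put
\begin{align*}
L=2a(2a+1),\qquad w=\rho^{2a},\qquad\lambda=w\rho=\rho^{2a+1}.
\end{align*}
In the ring $\F[z]/(z^{2L})$, consider the basis
\begin{align*}
g=\rho^{-L}\sum_{k=0}^{2L-1}\rho^{2L-1-k}z^k,\qquad f_k=z^k\quad(0\leq k\leq2L-2).
\end{align*}
Multiplication by $z$ is nilpotent, and it acts by
\begin{align*}
zg=\rho g-\rho^Lf_0,\qquad zf_k=f_{k+1}\quad(k<2L-2),\qquad zf_{2L-2}=\rho^Lg-\sum_{k=0}^{2L-2}\rho^{2L-1-k}f_k.
\end{align*}
Its matrix on $\F\oplus\F^{2L-1}$ is therefore a nilpotent matrix of the form
\begin{align}\label{e:Arho}
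A_\rho=\rho\oplus B_\rho+O(\rho^L),\qquad\|B_\rho\|\leq1.
\end{align}

Choose a basis $g_1,\ldots,g_a$ of $G$ such that $bg_s\in\mathrm{span}\{g_1,\ldots,g_{s-1}\}$ and each $H_m$ is spanned by an initial segment. Attach to each $g_s$ a copy $Y_s$ of $\F^{2L-1}$. With $H_{r+1}=\{0\}$, let $\F^{k_m}$ be the sum of the spaces $Y_s$ for which $g_s\in H_m\setminus H_{m+1}$. The integers $k_m$ do not depend on $\rho$. Define
\begin{align*}
d_1=(b\oplus0)+\bigoplus_{s=1}^awA_\rho,
\end{align*}
where the $s$-th summand acts on $\F g_s\oplus Y_s$. With respect to these subspaces, $d_1$ is block triangular with nilpotent diagonal entries $wA_\rho$. Hence $d_1$ is nilpotent, and it satisfies (a). By \eqref{e:Arho},
\begin{align*}
d_1=d_0+O(w\rho^L),\qquad\text{where }d_0=(b+\lambda I)\oplus wB_\rho\oplus\cdots\oplus wB_\rho.
\end{align*}
In particular, $d_1\ra b\oplus0$ as $\rho\ra0$.

By Hermite interpolation there is a polynomial $P$ of degree at most $2a-1$ with
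\begin{align*}
P(z)\equiv z\pmod{z^a},\qquad P(z)\equiv0\pmod{(z-1)^a}.
\end{align*}
Put $h(z)=\lambda P(z/\lambda)$, which satisfies (b). Since $b^a=0$, we have $h(b+\lambda I)=0$. Moreover,
\begin{align*}
h(wB_\rho)=\lambda P(B_\rho/\rho)=O(\rho^{2a+1}\rho^{-(2a-1)})=O(\rho^2).
\end{align*}
Thus $h(d_0)=O(\rho^2)$. The coefficients of $h$ are $O(\lambda^{-2a})=O(\rho^{-L})$, so $h(d_1)-h(d_0)=O(w)$. It follows that $d_1$ and $h$ satisfy (c) when $\rho$ is small.

It remains to make $d_1$ cyclic. Fix such a $\rho$. Choose a basis in which $d_1$ is strictly upper triangular and the subspaces in (a) are spanned by initial segments. Let $d$ be obtained by adding a scalar $t$ to every entry on the first superdiagonal. For all but finitely many $t$, these entries are then non-zero, and $d$ is a block. It satisfies (a), and for small $t$ it satisfies (c) by continuity. This completes the proof.

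\end{document}
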